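\documentclass[a4paper,twoside]{article}
\usepackage{a4,amssymb,amsmath,amsthm}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\allowdisplaybreaks[2]
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Om}{\Omega}
\newcommand{\bdy}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Sol}{\mathcal{S}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\loc}{_{\rm loc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dvg}{div}
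\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Nonuniqueness in the Dirichlet problem for $p$-harmonic mappings with continuous boundary data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\small
{\bf Abstract}. We study the Dirichlet problem for $p$-harmonic mappings from a bounded $C^1$ domain in $\R^n$ to $\R^m$, where $n,m\ge2$, $1<p<\infty$ and $p\ne2$. Every continuous boundary mapping admits a solution that is continuous up to the boundary. We prove that this solution need not be unique: for a dense set of continuous data there is a continuum of solutions. In the ball, given a compact subset and an accuracy, there is a single boundary mapping whose solutions approximate, on that subset and to that accuracy, every $p$-harmonic mapping bounded by one. On the other hand, uniqueness holds for continuous data of finite energy and for a residual set of continuous data.
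}

\bigskip
\noindent
{\small \emph{Key words and phrases}: boundary layer, comparison principle, Dirichlet problem, nonuniqueness, oscillating boundary data, $p$-harmonic mappings, $p$-Laplace system, resolutivity.
}

\medskip
\noindent
{\small Mathematics Subject Classification (2020): Primary: 35J92; Secondary: 31C45, 35A02, 35B27, 35J57.
}

\section{Introduction}

Let $\Om\subset\R^n$ be a bounded domain and let $f:\bdy\Om\to\R^m$ be continuous. The classical Dirichlet problem for the $p$-Laplacian, $1<p<\infty$, is to find $u\in C(\overline\Om;\R^m)\cap W^{1,p}\loc(\Om;\R^m)$ such that
\begin{equation}\label{eq:DP}
 \dvg(|Du|^{p-2}Du)=0\ \text{ in }\Om,\qquad u=f\ \text{ on }\bdy\Om.
\end{equation}
When $f$ is Lipschitz, minimizing the strictly convex energy $\int_\Om|Du|^p\,dx$ gives a natural candidate $Hf$. A continuous $f$ need not have any extension of finite energy, and so one has to ask whether such data still determine a solution.

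For real-valued data this question leads to the Perron method and to the notion of resolutivity. Continuous functions on the topological boundary are resolutive, both in $\R^n$ and in metric measure spaces, see~\cite{HKM,BBS2}. Much work has gone into finer boundaries. For domains that are finitely connected at the boundary, continuous data on the Mazurkiewicz boundary determine a unique bounded solution~\cite{BBSdir,Bj}. For the prime end boundary of more general domains, Estep--Shanmugalingam~\cite{ES} and Adamowicz--Shanmugalingam~\cite{AS} obtained resolutivity under Lipschitz assumptions on the data, and \cite{AS} proves a Kellogg property for those continuous data that are resolutive. The standard passage from Lipschitz to continuous data uses uniform approximation and the inequality
\begin{equation}\label{eq:contraction}
 \sup_\Om|Hf-Hg|\le\sup_{\bdy\Om}|f-g|,
\end{equation}
which is a form of the comparison principle.

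For mappings, that is for $m\ge2$, there is no Perron method, but much of the scalar theory survives. Solutions of the system are local minimizers of the energy, they are of class $C^{1,\alpha}$ in the interior~\cite{Uh,To,AF}, and $|u|$ obeys the maximum principle. It is thus natural to expect that~\eqref{eq:DP} is well posed at least in a ball. There all of the boundaries mentioned above coincide with the sphere, and every boundary point is regular.

The purpose of this paper is to show that this expectation is false for every $p\ne2$ and all $n,m\ge2$. In each bounded $C^1$ domain, problem~\eqref{eq:DP} has a continuum of solutions for a dense set of continuous $f$, see Corollary~\ref{cor:dense} and Theorem~\ref{thm:structure}. This follows from our main result, Theorem~\ref{thm:main}, which says that arbitrarily many unrelated solutions can be given the same boundary values at an arbitrarily small cost in the interior. In the unit ball it takes the following form, see Corollary~\ref{cor:ball}.

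\medskip
\noindent\emph{For every $r<1$ and $\eps>0$ there is a continuous $f$, with $|f|\le C(m,p)$, such that every $p$-harmonic mapping $v$ with $|v|\le1$ is within $\eps$ on $B(0,r)$ of a solution of~\eqref{eq:DP}.}
\medskip

We complement this by proving existence for all continuous data, and uniqueness for continuous data of finite energy and for generic continuous data. Our construction does not produce H\"older continuous data, see Remark~\ref{rem:open}.

We know of no earlier example of nonuniqueness for~\eqref{eq:DP}. Colombo and Tione~\cite{CT} obtained nonuniqueness for very weak solutions of the scalar equation, but their solutions lie outside $W^{1,p}\loc$, whereas ours are $C^{1,\alpha}$ local minimizers. The closest work in method is that of Wolff~\cite{Wo}, extended to $p<2$ by Lewis~\cite{Le} and developed further in~\cite{LMW}. Wolff discovered that the limit at infinity of a periodic $p$-harmonic function in a half-plane can differ from its boundary mean, and he disproved Fatou's theorem by superposing such oscillations at widely separated frequencies. Both ideas are used here. The description of oscillating data by the limit of a half-space problem comes from boundary homogenization, see e.g.~\cite{GM,FZ}. The new observation is that, for mappings, Wolff's phenomenon forces this limit to \emph{expand} some distances. Two sets of boundary data can therefore be moved closer together, by a fixed factor, with almost no change in their solutions. Iterating this step makes the data equal while the solutions stay apart.

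The paper is organized as follows. Section~\ref{sec:prelim} collects basic facts about $p$-harmonic mappings and proves existence, compactness, and uniqueness for data of finite energy. In Section~\ref{sec:cell} we study periodic solutions in a half-plane and prove the expansion property, Theorem~\ref{thm:expand}. Section~\ref{sec:osc} deals with rapidly oscillating data. The arguments there must avoid the comparison principle. The main theorem is proved in Section~\ref{sec:main} and illustrated by examples in Section~\ref{sec:ex}. In Section~\ref{sec:size} we describe the size of the solution set.

\section{Notation and preliminaries}\label{sec:prelim}

Throughout, $1<p<\infty$ and $p'=p/(p-1)$. We write $\R^n_+=\{x\in\R^n:x_n>0\}$, and $\|\cdot\|$ denotes the supremum norm over the domain of definition of the data. The letter $\eta$ always stands for a smooth compactly supported function with $0\le\eta\le1$.

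\subsection{$p$-harmonic mappings}

Matrices carry the Hilbert--Schmidt inner product $X:Y$ and the associated norm. Put
\[
 \A(X)=|X|^{p-2}X,\qquad V(X,Y)=(|X|+|Y|)^{p-2}|X-Y|^2,
\]
with $\A(0)=0$ and $V(0,0)=0$. We use the standard inequalities
\begin{equation}\label{eq:mono}
\begin{split}
 V(X,Y)&\le C(\A(X)-\A(Y)):(X-Y),\\
 |\A(X)-\A(Y)|&\le C(|X|+|Y|)^{p-2}|X-Y|.
\end{split}
\end{equation}
With $V=V(X,Y)$ we also have
\begin{equation}\label{eq:V}
 |X-Y|\le
 \begin{cases}
 V^{1/p}&\text{if }p\ge2,\\
 CV^{1/p}+CV^{1/2}|Y|^{(2-p)/2}&\text{if }p<2.
 \end{cases}
\end{equation}
For the second line, consider separately the cases $|X-Y|\ge|Y|$ and $|X-Y|<|Y|$.

A mapping $u\in W^{1,p}\loc(G;\R^m)$ is \emph{$p$-harmonic} in an open set $G$ if $\int_G\A(Du):D\psi\,dx=0$ for all $\psi\in C_c^\infty(G;\R^m)$. Apart from standard facts on Sobolev spaces, the only result we import is the following interior estimate. It is due to Uhlenbeck~\cite{Uh} for $p\ge2$, and to Tolksdorf~\cite{To} and Acerbi--Fusco~\cite{AF} for $p<2$; see also~\cite{DSV}.

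\begin{thm}\label{thm:reg}
There are $\alpha,C>0$, depending only on $n,m,p$, such that if $u$ is $p$-harmonic in $B(x,3r)$, then $u\in C^{1,\alpha}(B(x,r))$ and
\[
 \sup_{B(x,r)}|Du|+r^\alpha[Du]_{C^\alpha(B(x,r))}
 \le C\Big(r^{-n}\int_{B(x,2r)}|Du|^p\,dx\Big)^{1/p}.
\]
\end{thm}

By the Caccioppoli inequality the right-hand side is at most $Cr^{-1}\sup_{B(x,3r)}|u|$. Hence a uniformly bounded sequence of $p$-harmonic mappings has a subsequence converging in $C^1\loc$ to a $p$-harmonic mapping. Moreover, bounded $p$-harmonic mappings on $\R^n$ are constant.

\begin{lem}\label{lem:liouville}
Let $u$ be bounded and $p$-harmonic in $\R^n_+$. If its extension by zero belongs to $W^{1,p}\loc(\R^n;\R^m)$, then $u=0$.
\end{lem}

\begin{proof}
The odd reflection of $u$ is bounded and $p$-harmonic in $\R^n$. It is therefore constant, and hence zero.
\end{proof}

For $\eps>0$ and $z\in\R^m$ let $\chi_\eps(z)=(1-\eps/|z|)_+$ and $T_\eps(z)=\chi_\eps(z)^pz$. The mapping $T_\eps$ is of class $C^1$ and vanishes for $|z|\le\eps$. Its derivative is symmetric, and
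\begin{equation}\label{eq:T}
 \chi_\eps^p\,I\le T_\eps'\le p\chi_\eps^{p-1}I,\qquad |T_\eps(z)-z|\le p\eps.
\end{equation}

\subsection{Sobolev solutions and classical solutions}

Let $\Om$ be a bounded domain. For $h\in W^{1,p}(\Om;\R^m)$ we denote by $Hh$ the minimizer of the $p$-energy in $h+W^{1,p}_0(\Om;\R^m)$. It is the only $p$-harmonic mapping in this class. Lipschitz data on $\bdy\Om$ are tacitly extended to bounded Lipschitz mappings on $\R^n$, and $Hh$ does not depend on the extension. Clearly $H(h+b)=Hh+b$ for $b\in\R^m$.

\begin{deff}
For $f\in C(\bdy\Om;\R^m)$, let $\Sol(f)$ be the set of all $u\in C(\overline\Om;\R^m)$ that are $p$-harmonic in $\Om$ and equal to $f$ on $\bdy\Om$.
\end{deff}

Suppose that $u\in\Sol(f)$, or that $f$ is Lipschitz and $u=Hf$. If $\eps>\|f\|$, then $T_\eps(u)$ is an admissible test mapping, and \eqref{eq:T} shows that $T_\eps(u)=0$. This gives the maximum principle
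\begin{equation}\label{eq:max}
 |u|\le\|f\|\quad\text{in }\Om.
\end{equation}

\begin{lem}\label{lem:unique}
If $h\in W^{1,p}(\Om;\R^m)\cap C(\overline\Om;\R^m)$ and $u\in\Sol(h|_{\bdy\Om})$, then $u=Hh$.
\end{lem}

\begin{proof}
Put $w=u-h$. Then $T_\eps(w)$ has compact support in $\Om$. Testing with it and using~\eqref{eq:T} gives
\[
 \int_\Om\chi_\eps(w)^p|Du|^p\,dx\le p\int_\Om\chi_\eps(w)^{p-1}|Du|^{p-1}|Dh|\,dx.
\]
By H\"older's inequality the left-hand side is at most $p^p\int_\Om|Dh|^p\,dx$. Let $\eps\to0$, and recall that $Du=Dh$ a.e.\ on $\{w=0\}$. We obtain $u\in W^{1,p}(\Om;\R^m)$. Then $T_\eps(w)\to w$ in $W^{1,p}$ by dominated convergence. Hence $w\in W^{1,p}_0(\Om;\R^m)$, and so $u=Hh$.
\end{proof}

\subsection{Boundary behavior in $C^1$ domains}

From now on $\Om$ is a bounded domain of class $C^1$. Put $d(x)=\dist(x,\bdy\Om)$ and $\Om_t=\{x\in\Om:d(x)>t\}$ for $t\ge0$.

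We shall use the following \emph{blow-up}. Let $x_j\in\Om$ and $\rho_j\to0^+$. Choose a point $\xi_j\in\bdy\Om$ nearest to $x_j$ and an orthogonal matrix $Q_j$ taking $e_n$ to the inner unit normal at $\xi_j$, and set
\begin{equation}\label{eq:blowup}
 \Sigma_j(x)=\xi_j+\rho_jQ_jx,\qquad\text{so that}\quad x_j=\Sigma_j\big(\rho_j^{-1}d(x_j)e_n\big).
\end{equation}
Suppose that $t_j\ge0$ and $t_j/\rho_j\to0$. Since $\bdy\Om$ is compact and $C^1$, each compact subset of $\{x_n>0\}$ lies in $\Sigma_j^{-1}(\Om_{t_j})$ for large $j$, and each compact subset of $\{x_n<0\}$ is disjoint from it for large $j$.

\begin{lem}\label{lem:bdry}
Given $M,\eps>0$, there is $\kappa\in(0,1)$ with the following property. Let $\xi\in\bdy\Om$, $0<r\le1$ and $t\ge0$, and let $u$ be $p$-harmonic in $\Om$ with $|u|\le M$. Assume that one of the following holds:
\begin{itemize}
\item[\textup{(a)}] $u$ is continuous on $\overline{\Om_t}$, and $|u|<\kappa$ on $\bdy\Om_t\cap B(\xi,r)$;
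\item[\textup{(b)}] $t=0$ and $u=Hh$, where $h$ is Lipschitz and $|h|<\kappa$ on $\bdy\Om\cap B(\xi,r)$.
\end{itemize}
Then $|u(x)|<\eps$ for all $x\in\Om\cap B(\xi,\kappa r)$ with $d(x)\ge t/\kappa$.
\end{lem}

\begin{proof}
Let $\supp\eta\subset B(\xi,r)$. In both cases the restriction of $\eta^pT_\kappa(u)$ to $\Om_t$ belongs to $W^{1,p}_0(\Om_t;\R^m)$ and is an admissible test mapping. By~\eqref{eq:T} and H\"older's inequality,
\[
 \int_{\Om_t}\eta^p\chi_\kappa(u)^p|Du|^p\,dx\le(pM)^p\int|\nabla\eta|^p\,dx.
\]
Let $w=T_{2\kappa}(u)$ in $\Om_t$ and $w=0$ elsewhere. Then $w\in W^{1,p}\loc(B(\xi,r);\R^m)$. Since $\chi_\kappa(u)\ge1/2$ where $|u|\ge2\kappa$, we get
\begin{equation}\label{eq:w}
 \int\eta^p|Dw|^p\,dx\le CM^p\int|\nabla\eta|^p\,dx,\qquad |w-u|\le2p\kappa\ \text{ in }\Om_t.
\end{equation}

Suppose that the conclusion fails for each $\kappa=1/j$, with a mapping $u_j$ and a point $x_j$. Let $w_j$ be the corresponding truncation, and blow up with $\rho_j=d(x_j)\le r_j/j$. Then $t_j/\rho_j\le1/j$, and the preimage under $\Sigma_j$ of the given ball of radius $r_j$ contains $B(0,j-2)$. Along a subsequence, $u_j\circ\Sigma_j$ converges locally uniformly in $\R^n_+$ to a bounded $p$-harmonic mapping $u$ with $|u(e_n)|\ge\eps$. By~\eqref{eq:w}, the mappings $w_j\circ\Sigma_j$ are bounded in $W^{1,p}\loc(\R^n)$ and converge a.e.\ to the zero extension of $u$. Lemma~\ref{lem:liouville} gives $u=0$, a contradiction.
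\end{proof}

\begin{prop}\label{prop:exist}
\textup{(a)} If $h$ is Lipschitz on $\bdy\Om$, then $\Sol(h)=\{Hh\}$.

\textup{(b)} If $f_k\to f$ in $C(\bdy\Om;\R^m)$ and $u_k\in\Sol(f_k)$, then a subsequence of $\{u_k\}_k$ converges uniformly on $\overline\Om$ to an element of $\Sol(f)$.

In particular, $\Sol(f)$ is nonempty and compact for every continuous $f$.
\end{prop}

\begin{proof}
Lemma~\ref{lem:bdry}(b), applied to $Hh-h(\xi)$, shows that $Hh(x)\to h(\xi)$ as $x\to\xi\in\bdy\Om$. Together with Lemma~\ref{lem:unique} this proves (a).

In (b), the mappings $u_k$ are uniformly bounded by~\eqref{eq:max}. They are equicontinuous at interior points by Theorem~\ref{thm:reg}. They are equicontinuous at each $\xi\in\bdy\Om$ by Lemma~\ref{lem:bdry}(a), applied to $u_k-f_k(\xi)$ with $t=0$. The Arzel\`a--Ascoli theorem now yields (b). For the last claim, approximate $f$ by Lipschitz mappings.
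\end{proof}

\begin{deff}
Let $\Sol_0(f)\subset\Sol(f)$ be the set of all uniform limits of sequences $Hh_k$, where the $h_k$ are Lipschitz and $h_k\to f$ uniformly on $\bdy\Om$.
\end{deff}

\emph{In the rest of the paper we assume that $n\ge2$, $m\ge2$ and $p\ne2$, and that $\Om\subset\R^n$ is a bounded $C^1$ domain.}

\section{The limit of a periodic solution is not a contraction of its data}\label{sec:cell}

Let $\T=\R/2\pi\mathbb Z$ and $S=\T\times(0,\infty)$, with coordinates $(x,y)$. Let $\mathcal D$ consist of the mappings $U$ that belong to $W^{1,p}(\T\times(0,R))$ for all $R>0$ and satisfy $\int_S|DU|^p<\infty$. A \emph{profile} is a Lipschitz mapping $\Phi:\T\to\R^k$, for some $k\ge1$.

By the direct method and strict convexity, the energy has a unique minimizer $U_\Phi$ among the elements of $\mathcal D$ with trace $\Phi$. Among these it is characterized by
\begin{equation}\label{eq:EL}
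 \int_S\A(DU_\Phi):D\psi=0\quad\text{for all }\psi\in\mathcal D\text{ with zero trace}.
\end{equation}
The periodic lift of $U_\Phi$ is $p$-harmonic in $\R^2_+$. Composing with the nearest point projection onto a ball does not increase the energy, so $|U_\Phi|\le\|\Phi\|$. Test mappings in~\eqref{eq:EL} that depend only on $y$ give
\begin{equation}\label{eq:flux}
 \int_\T|DU_\Phi|^{p-2}\bdy_yU_\Phi\,dx=0\quad\text{for all }y>0.
\end{equation}

Let $E(y)$ be the energy of $U_\Phi$ on $\T\times(y,\infty)$, and let $b$ be its mean value on $\T\times(y,y+1)$. Compare $U_\Phi$ with $b+\varphi(U_\Phi-b)$, where $\varphi$ equals $1$ below height $y$, equals $0$ above height $y+1$, and is linear in between. The Poincar\'e inequality gives $E(y)\le C(E(y)-E(y+1))$. Thus $E$ decays exponentially, and by Theorem~\ref{thm:reg} there are $C,\gamma>0$ with
\begin{equation}\label{eq:decay}
 |DU_\Phi(x,y)|\le Ce^{-\gamma y}\quad\text{for }y\ge1.
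\end{equation}

\begin{deff}
The \emph{limit} of the profile $\Phi$ is the vector $\Lambda(\Phi)=\lim_{y\to\infty}U_\Phi(x,y)$. By~\eqref{eq:decay} this limit exists, is uniform in $x$, and does not depend on $x$.
\end{deff}

Uniqueness of the minimizer gives the rules
\begin{equation}\label{eq:sym}
 \Lambda(\Phi(\cdot+t))=\Lambda(\Phi),\qquad
 \Lambda(U_\Phi(\cdot,y))=\Lambda(\Phi),\qquad
 \Lambda(J\Phi+b)=J\Lambda(\Phi)+b.
\end{equation}
Here $b\in\R^l$, and $J:\R^k\to\R^l$ is a scalar multiple of a linear isometric embedding. For the last rule, note that the orthogonal projection onto the range of $J$ does not increase the energy. We identify $\R^2$ with $\C$. Then $\Lambda(a\Phi+b)=a\Lambda(\Phi)+b$ for $a,b\in\C$, and real profiles have real limits.

The next lemma is a version of the theorem of Wolff~\cite{Wo} and Lewis~\cite{Le}, who obtained a real profile. For complex profiles there is a short proof, which we include.

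\begin{lem}\label{lem:wolff}
There is a profile $\Phi:\T\to\C$ with $\Lambda(\Phi)\ne\frac1{2\pi}\int_\T\Phi\,dx$.
\end{lem}

\begin{proof}
Suppose not. By the second rule in~\eqref{eq:sym}, the mean of $U_\Phi(\cdot,y)$ then equals that of $\Phi$, for every complex profile $\Phi$ and every $y>0$.

Let $\lambda=(p-1)^{-1/2}$ and $U(x,y)=e^{-\lambda y+ix}$. Then $|DU|^2=(1+\lambda^2)e^{-2\lambda y}$, and
\[
 \dvg(|DU|^{p-2}DU)=|DU|^{p-2}\big(\lambda^2(p-1)-1\big)U=0.
\]
As $DU$ decays exponentially, $U$ satisfies~\eqref{eq:EL}. So $U$ is the minimizer for the profile $e^{ix}$.

For $0<s<1$ let $U_s$ be the minimizer for the profile $e^{ix}+se^{2ix}$, and put $V_s=V(DU_s,DU)$ and $\psi=(1-y)_+e^{2ix}$. Test both equations with $U_s-U-s\psi$. By~\eqref{eq:mono} and the Cauchy--Schwarz inequality,
\[
 \int_SV_s\le Cs\Big(\int_SV_s\Big)^{1/2}\Big(\int_{\T\times(0,1)}(|DU_s|+|DU|)^{p-2}\Big)^{1/2}.
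\]
The last factor is bounded independently of $s$. For $p>2$ this is because the energies of the $U_s$ are bounded, and for $p<2$ it is because $|DU|$ is bounded away from zero on $\T\times(0,1)$. Hence
\begin{equation}\label{eq:Vs}
 \int_SV_s\le Cs^2.
\end{equation}

Put $w_s=(U_s-U)/s$ and $q=\min\{p,2\}$. Then $w_s$ is bounded in $W^{1,q}(\T\times(0,R))$ for every $R$. For $p>2$ this follows from $|DU|^{p-2}|Dw_s|^2\le V_s/s^2$, and for $p<2$ from~\eqref{eq:V} and $s^{2/p}\le s$. Along a sequence $s\to0$, $w_s$ converges weakly in these spaces to some $w$. This $w$ has trace $e^{2ix}$, and $w(\cdot,y)$ has mean zero for every $y$.

By Theorem~\ref{thm:reg}, $DU_s\to DU$ locally uniformly in $S$, and $DU$ vanishes nowhere. Therefore \eqref{eq:Vs} and weak lower semicontinuity give
\begin{equation}\label{eq:finite}
 \int_Se^{-\lambda(p-2)y}|Dw|^2<\infty.
\end{equation}
For the same reason, $s^{-1}(\A(DU_s)-\A(DU))$ converges weakly in $L^q\loc(S)$ to $\A'(DU)Dw$. Passing to the limit in~\eqref{eq:flux}, we obtain
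\[
 \int_\T\Big(w_y+(p-2)\frac{DU:Dw}{|DU|^2}\,U_y\Big)dx=0\quad\text{for a.e. }y.
\]
The term $w_y$ integrates to zero. Since $p\ne2$, it follows that $\int_\T(DU:Dw)e^{ix}\,dx=0$.

Now $DU:Dw=e^{-\lambda y}\Re Z$, where $Z=e^{-ix}(-iw_x-\lambda w_y)$. We have $\int_\T Ze^{ix}\,dx=0$, and so also $\int_\T Ze^{-ix}\,dx=0$. For the Fourier coefficient $a(y)=\frac1{2\pi}\int_\T we^{-2ix}\,dx$ this means that $2a-\lambda a'=0$. As $a(0)=1$, we get $a(y)=e^{2y/\lambda}$. Hence
\[
 \int_\T|Dw|^2\,dx\ge8\pi e^{4y/\lambda}.
\]
This contradicts~\eqref{eq:finite}, because $\lambda(p-2)<\lambda(p-1)=1/\lambda$.
\end{proof}

For real profiles the comparison principle makes $\Lambda$ a contraction in the supremum norm, although it is not linear. The first main result of the paper says that for complex profiles it is not a contraction.

\begin{thm}\label{thm:expand}
There are profiles $A,B:\T\to\C$ such that
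\[
 \Lambda(A)=\Lambda(B)=0\qquad\text{and}\qquad\theta:=\|1+B-A\|<1.
\]
\end{thm}

\begin{proof}
It suffices to find profiles $\Phi_0,\Phi_1$ with $\|\Phi_1-\Phi_0\|<|z|$, where $z=\Lambda(\Phi_1)-\Lambda(\Phi_0)$. Indeed, we may then take
\[
 A=\frac{\Phi_0-\Lambda(\Phi_0)}{z},\qquad B=\frac{\Phi_1-\Lambda(\Phi_1)}{z},
\]
for which $1+B-A=(\Phi_1-\Phi_0)/z$. So assume, to the contrary, that
\begin{equation}\label{eq:1lip}
 |\Lambda(\Phi_1)-\Lambda(\Phi_0)|\le\|\Phi_1-\Phi_0\|\quad\text{for all complex profiles }\Phi_0,\Phi_1.
\end{equation}

Let $\Phi=\varphi+i\psi$ with $\varphi,\psi$ real. For $t\in\R$, apply~\eqref{eq:1lip} to $\Phi+t$ and $\varphi$ to get
\[
 |\Lambda(\Phi)-\Lambda(\varphi)+t|^2\le\|\psi\|^2+t^2.
\]
Letting $t\to\pm\infty$ shows that $\Re\Lambda(\Phi)=\Lambda(\Re\Phi)$. The same identity for $-i\Phi$ and for $(1-i)\Phi$ gives
\[
 \Im\Lambda(\Phi)=\Lambda(\psi),\qquad \Re\Lambda(\Phi)+\Im\Lambda(\Phi)=\Lambda(\varphi+\psi).
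\]
Thus $\Lambda(\varphi+i\psi)=\Lambda(\varphi)+i\Lambda(\psi)$ and $\Lambda(\varphi+\psi)=\Lambda(\varphi)+\Lambda(\psi)$, so $\Lambda$ is linear. By translation invariance,
\[
 \Lambda(\Phi)=\Lambda\Big(\frac1N\sum_{k=1}^N\Phi(\cdot+2\pi k/N)\Big)\quad\text{for every }N.
\]
The averages on the right converge uniformly to the mean of $\Phi$. By~\eqref{eq:1lip}, $\Lambda(\Phi)$ equals this mean, which contradicts Lemma~\ref{lem:wolff}.
\end{proof}

\begin{remk}
For linear elliptic systems, a related rigidity of the maximum modulus principle with constant one is known from the work of Kresin and Maz'ya~\cite{KM}. For a linear system in a smooth domain, a constant larger than one causes no loss of uniqueness. In our situation the expansion is generated by the data themselves, and so it can be repeated at infinitely many scales.
\end{remk}

\section{Rapidly oscillating boundary data}\label{sec:osc}

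In this section we show that a rapid oscillation whose profile has limit zero is not seen from the interior. We first treat the half-space, where periodicity of the solution cannot be assumed.

For a profile $\Phi:\T\to\R^m$ and $M\ge\|\Phi\|$, let $\HH(\Phi,M)$ be the class of $p$-harmonic mappings $u$ in $\R^n_+$ such that $|u|\le M$ and the zero extension of $u(x)-\Phi(x_1)$ belongs to $W^{1,p}\loc(\R^n;\R^m)$.

\begin{lem}\label{lem:half}
For each $\eps>0$ there is $L>0$ such that $|u(x)-\Lambda(\Phi)|<\eps$ whenever $u\in\HH(\Phi,M)$ and $x_n\ge L$.
\end{lem}

\begin{proof}
The mapping $U(x)=U_\Phi(x_1,x_n)$ belongs to $\HH(\Phi,M)$. Let $u\in\HH(\Phi,M)$, and put $w=u-U$ and $V=V(Du,DU)$. Integrals below are over $\R^n_+$, and constants may depend on $M$. We claim that
\begin{equation}\label{eq:diff}
 \int\eta^pV\le C\int|\nabla\eta|^p\quad\text{for all cutoff functions $\eta$ on $\R^n$}.
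\end{equation}
Testing both equations with $\eta^pw$ gives
\[
 \int\eta^pV\le C\int\eta^{p-1}(|Du|+|DU|)^{p-2}|Dw|\,|w|\,|\nabla\eta|.
\]
If $p<2$, then $(|Du|+|DU|)^{p-2}|Dw|\le V^{1/p'}$, and \eqref{eq:diff} follows from Young's inequality.

If $p>2$, the same quantity is at most $CV^{1/p'}+CV^{1/2}|DU|^{(p-2)/2}$. Young's inequality then gives, for every $\sigma>0$,
\begin{align}
 \int\eta^pV&\le C\int|\nabla\eta|^p+C\int\eta^{p-2}|DU|^{p-2}|w|^2|\nabla\eta|^2\notag\\
 &\le C_\sigma\int|\nabla\eta|^p+\sigma\int\eta^p|DU|^p|w|^2.\label{eq:absorb}
\end{align}
To estimate the last integral, test the equation for $U$ with $\eta^p|w|^2U$. We get
\[
 \int\eta^p|DU|^p|w|^2\le M\int|DU|^{p-1}\big(2\eta^p|w||Dw|+p\eta^{p-1}|w|^2|\nabla\eta|\big).
\]
Since $|DU|^{p-2}|Dw|^2\le V$, Young's inequality yields
\[
 \int\eta^p|DU|^p|w|^2\le C\int\eta^pV+C\int|\nabla\eta|^p.
\]
Inserting this in~\eqref{eq:absorb} with $\sigma$ small proves~\eqref{eq:diff}.

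Suppose now that the lemma is false. Then there are $u_j\in\HH(\Phi,M)$, $z_j\in\bdy\R^n_+$ and $R_j\to\infty$ with $|u_j(z_j+R_je_n)-\Lambda(\Phi)|\ge\eps$. Put
\[
 v_j(x)=u_j(z_j+R_jx),\quad U_j(x)=U(z_j+R_jx),\quad w_j=v_j-U_j,\quad V_j=V(Dv_j,DU_j),
\]
and extend $w_j$ and $V_j$ by zero. Along a subsequence, $v_j\to v$ locally uniformly in $\R^n_+$, where $v$ is bounded and $p$-harmonic. Also $U_j\to\Lambda(\Phi)$. Thus $w_j$ converges boundedly a.e.\ to the zero extension $w$ of $v-\Lambda(\Phi)$.

The estimate~\eqref{eq:diff} is scale invariant, so $V_j$ is bounded in $L^1\loc(\R^n)$. If $p>2$, then \eqref{eq:V} shows that $w\in W^{1,p}\loc(\R^n;\R^m)$. If $p<2$, then $\int_S|DU_\Phi|^{2-p}<\infty$ by~\eqref{eq:decay} and the inequality $0<2-p<p$. By periodicity, for each $\rho\ge1$,
\[
 \int_{B(0,\rho)\cap\R^n_+}|DU_j|^{2-p}\le C_\rho R_j^{1-p}\int_S|DU_\Phi|^{2-p}\to0.
\]
So \eqref{eq:V} bounds $|Dw_j|$ by the sum of a function that is bounded in $L^p\loc(\R^n)$ and a function that tends to zero in $L^1\loc(\R^n)$. Hence $|\int w\,\bdy_i\varphi|\le C_\rho\|\varphi\|_{L^{p'}}$ for all $\varphi\in C_c^\infty(B(0,\rho))$ and all $i$, and again $w\in W^{1,p}\loc(\R^n;\R^m)$.

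In both cases Lemma~\ref{lem:liouville} gives $v\equiv\Lambda(\Phi)$. This contradicts $|v(e_n)-\Lambda(\Phi)|\ge\eps$.
\end{proof}

\begin{prop}\label{prop:hom}
Let $h:\R^n\to\R^m$ and $\zeta:\R^n\to[0,1]$ be bounded and Lipschitz. Let $e$ be a unit vector that is not normal to $\bdy\Om$ at any point of $\bdy\Om\cap\supp\zeta$. Let $\Psi:\T\to\R^m$ be a profile with $\Lambda(\Psi)=0$, and put
\[
 h_\delta(x)=h(x)+\zeta(x)\Psi(x\cdot e/\delta).
\]
Then $Hh_\delta\to Hh$ locally uniformly in $\Om$ as $\delta\to0^+$.
\end{prop}

\begin{proof}
Write $u_\delta=Hh_\delta$ and $M=\sup_{\R^n}|h|+\|\Psi\|$, so that $|u_\delta|\le M$. Fix $\xi\in\bdy\Om$ and $\eps>0$. Let $\kappa$ be given by Lemma~\ref{lem:bdry} for $2M$ and $\eps$. We claim that there are $L>0$ and $r\in(0,1]$ such that
\begin{equation}\label{eq:layer}
 |u_\delta(x)-h(\xi)|<\kappa\quad\text{whenever }\delta<r,\ x\in\Om\cap B(\xi,r)\text{ and }d(x)=L\delta.
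\end{equation}

Let $\Phi=h(\xi)+\zeta(\xi)\Psi$. Then $\Lambda(\Phi)=h(\xi)$ by~\eqref{eq:sym}. If $\zeta(\xi)>0$, let $\beta>0$ be the length of the tangential component of $e$ at $\xi$. If $\zeta(\xi)=0$, then $\Phi$ is constant and we put $\beta=1$. By Lemma~\ref{lem:half} we can choose $L$ so that
\begin{equation}\label{eq:choiceL}
 |v-h(\xi)|<\kappa\quad\text{on }\{x_n\ge\beta L\},\text{ for all }v\in\HH(\Phi,M).
\end{equation}
If \eqref{eq:layer} fails for every $r$, then there are $\delta_j\to0$ and $x_j\to\xi$ with $d(x_j)=L\delta_j$ and $|u_{\delta_j}(x_j)-h(\xi)|\ge\kappa$. Blow up as in~\eqref{eq:blowup} with $\rho_j=\delta_j/\beta$, and set $v_j=u_{\delta_j}\circ\Sigma_j$ and $F_j=h_{\delta_j}\circ\Sigma_j$.

The mappings $F_j$ are uniformly bounded and uniformly Lipschitz. Testing with $\eta^p(v_j-F_j)$ shows that the zero extensions of $v_j-F_j$ are bounded in $W^{1,p}\loc(\R^n)$. Pass to a subsequence along which $Q_j\to Q$, $\xi_j\cdot e/\delta_j\to t_0$ in $\T$, and $v_j\to v$ locally uniformly in $\R^n_+$. Then $F_j$ converges locally uniformly to
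\[
 F(x)=\Phi(t_0+\beta^{-1}Qx\cdot e),
\]
and the zero extension of $v-F$ belongs to $W^{1,p}\loc(\R^n)$. After an orthogonal change of the first $n-1$ variables, we have $F(x)=\Phi(t_0+x_1)$ on $\{x_n=0\}$. Thus a horizontal translate of $v$ belongs to $\HH(\Phi,M)$. But $|v(\beta Le_n)-h(\xi)|\ge\kappa$, which contradicts~\eqref{eq:choiceL}. This proves~\eqref{eq:layer}.

Now apply Lemma~\ref{lem:bdry}(a) to $u_\delta-h(\xi)$ with $t=L\delta$. For $\delta<r$ it gives
\[
 |u_\delta(x)-h(\xi)|<\eps\quad\text{for all }x\in\Om\cap B(\xi,\kappa r)\text{ with }d(x)\ge L\delta/\kappa.
\]
Consequently, every locally uniform limit $u$ of a sequence $u_{\delta_j}$ with $\delta_j\to0$ satisfies $|u-h(\xi)|\le\eps$ in $\Om\cap B(\xi,\kappa r)$. As $\xi$ and $\eps$ were arbitrary, $u\in\Sol(h)$. Hence $u=Hh$ by Proposition~\ref{prop:exist}(a). The family $\{u_\delta\}$ is precompact, so the proposition follows.
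\end{proof}

\section{Nonuniqueness for continuous boundary data}\label{sec:main}

The following lemma is the inductive step of the construction. It is important that its constants do not depend on the number of mappings.

\begin{lem}\label{lem:step}
There are $\vartheta\in(0,1)$ and $C_0>0$, depending only on $m$ and $p$, with the following property. Let $\tau>0$, and let $g,h_1,\dots,h_k$ be Lipschitz on $\bdy\Om$ with $\|h_l-g\|\le\tau$ for all $l$. Let $K\subset\Om$ be compact and let $\eps>0$. Then there are Lipschitz mappings $g',h_1',\dots,h_k'$ on $\bdy\Om$ such that, for all $l$,
\[
 \|g'-g\|\le C_0\tau,\qquad\|h_l'-g'\|\le\vartheta\tau,\qquad\sup_K|Hh_l'-Hh_l|<\eps.
\]
\end{lem}

\begin{proof}
Take $A$, $B$ and $\theta$ from Theorem~\ref{thm:expand}, and put $\sigma=(1-\theta)/4$. Choose points $a_1,\dots,a_N$ in the closed unit ball of $\R^m$ such that every point of this ball is within $\sigma$ of one of them. Since $m\ge2$, there are real-linear mappings $J_\nu:\C\to\R^m$ with $J_\nu1=a_\nu$ and $|J_\nu z|=|a_\nu||z|$ for all $z$. By~\eqref{eq:sym},
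\[
 \Lambda(J_\nu A)=\Lambda(J_\nu B)=0.
\]

Choose finitely many Lipschitz functions $\zeta_i:\R^n\to[0,1]$ with $\sum_i\zeta_i=1$ on $\bdy\Om$. We take the sets $\Gamma_i=\bdy\Om\cap\supp\zeta_i$ nonempty and so small that:
\begin{itemize}
\item[(i)] each $h_l-g$ has oscillation at most $\sigma\tau$ on $\Gamma_i$;
\item[(ii)] some unit vector $\omega_i$ is not normal to $\bdy\Om$ at any point of $\Gamma_i$.
\end{itemize}
By (i), for each $i$ and $l$ there is an index $\nu(i,l)$ with
\begin{equation}\label{eq:net}
 |h_l-g-\tau a_{\nu(i,l)}|\le2\sigma\tau\quad\text{on }\Gamma_i.
\end{equation}
Let $P_{i\nu l}=B$ if $\nu=\nu(i,l)$, and $P_{i\nu l}=A$ otherwise. For numbers $\delta_{i\nu}>0$ to be chosen, define
\begin{align*}
 g'(x)&=g(x)+\tau\sum_{i,\nu}\zeta_i(x)\,J_\nu A(x\cdot\omega_i/\delta_{i\nu}),\\
 h_l'(x)&=h_l(x)+\tau\sum_{i,\nu}\zeta_i(x)\,J_\nu P_{i\nu l}(x\cdot\omega_i/\delta_{i\nu}).
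\end{align*}

Order the pairs $(i,\nu)$ and add the corresponding terms one at a time. At each step the mappings constructed so far are fixed and Lipschitz, and the added profile has limit zero. By (ii) and Proposition~\ref{prop:hom}, we can take $\delta_{i\nu}$ so small that the solutions for all $l=1,\dots,k$ change as little as we wish on $K$. This gives $\sup_K|Hh_l'-Hh_l|<\eps$.

Clearly $\|g'-g\|\le N\|A\|\tau$. In the difference $h_l'-g'$ only the terms with $\nu=\nu(i,l)$ survive. For this value of $\nu$ we have, on $\bdy\Om$,
\[
 h_l'-g'=\sum_i\zeta_i\Big[(h_l-g-\tau a_\nu)+\tau J_\nu(1+B-A)(x\cdot\omega_i/\delta_{i\nu})\Big].
\]
By~\eqref{eq:net}, each bracket has norm at most $(2\sigma+\theta)\tau$ on $\Gamma_i$. The lemma follows with $\vartheta=(1+\theta)/2$ and $C_0=N\|A\|$.
\end{proof}

We can now prove the second, and principal, result of the paper.

\begin{thm}\label{thm:main}
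Let $n,m\ge2$, let $1<p<\infty$ with $p\ne2$, and let $\Om\subset\R^n$ be a bounded $C^1$ domain. There is a constant $C=C(m,p)$ such that the following holds.

Let $g\in C(\bdy\Om;\R^m)$, let $\tau,\eps>0$, and let $K\subset\Om$ be compact. Then there is $f\in C(\bdy\Om;\R^m)$ with $\|f-g\|\le C\tau$ such that, for every Lipschitz $h$ with $\|h-g\|\le\tau$, there is a solution $u\in\Sol_0(f)$ with
\[
 \sup_K|u-Hh|<\eps.
\]
\end{thm}

\begin{proof}
The mappings $Hh$, with $h$ Lipschitz and $\|h-g\|\le\tau$, are uniformly bounded by~\eqref{eq:max}. By Theorem~\ref{thm:reg} they form a precompact subset of $C(K;\R^m)$. We can therefore choose finitely many such data $h_1^0,\dots,h_k^0$ so that each of these $Hh$ is within distance less than $\eps/2$ on $K$ of some $Hh_l^0$.

Choose a Lipschitz $g^0$ with $\|g^0-g\|\le\tau$. Then $\|h_l^0-g^0\|\le2\tau$ for all $l$. Repeated use of Lemma~\ref{lem:step} gives Lipschitz mappings $g^j$ and $h_l^j$, $j\ge0$, such that
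\[
 \|h_l^j-g^j\|\le2\vartheta^j\tau,\qquad
 \|g^{j+1}-g^j\|\le2C_0\vartheta^j\tau,\qquad
 \sup_K|Hh_l^{j+1}-Hh_l^j|<2^{-j-2}\eps.
\]
Thus $g^j$ converges uniformly to a continuous $f$, and
\[
 \|f-g\|\le\Big(1+\frac{2C_0}{1-\vartheta}\Big)\tau.
\]
Moreover, for every $l$ the data $h_l^j$ converge uniformly to this same $f$ as $j\to\infty$. By Proposition~\ref{prop:exist}, a subsequence of $\{Hh_l^j\}_j$ converges uniformly to some $u_l\in\Sol_0(f)$. Summing the errors gives $\sup_K|u_l-Hh_l^0|\le\eps/2$, and the theorem follows.
\end{proof}

\begin{cor}\label{cor:dense}
The set of $f$ for which $\Sol_0(f)$ has more than one element is dense in $C(\bdy\Om;\R^m)$. In particular, the Dirichlet problem~\eqref{eq:DP} is not uniquely solvable for these $f$.
\end{cor}

\begin{proof}
Let $g$ be Lipschitz, let $b\in\R^m\setminus\{0\}$ and let $x_0\in\Om$. Apply Theorem~\ref{thm:main} with $\tau=|b|$, $\eps=\tau/2$ and $K=\{x_0\}$. The data $h=g$ and $h=g+b$ give $u_1,u_2\in\Sol_0(f)$ with $|u_2(x_0)-u_1(x_0)-b|<|b|$. Hence $u_1\ne u_2$, while $\|f-g\|\le C|b|$.
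\end{proof}

\begin{cor}\label{cor:ball}
Let $\Om$ be the unit ball, let $0<r<1$ and let $\eps>0$. There is $f\in C(\bdy\Om;\R^m)$ with $\|f\|\le C(m,p)$ and with the following property. For every $p$-harmonic $v:\Om\to\R^m$ with $|v|\le1$, there is $u\in\Sol(f)$ such that $|u-v|<\eps$ in $B(0,r)$.
\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} with $g=0$, $\tau=1$, $K=\overline{B(0,r)}$, and $\eps/2$ in place of $\eps$. For $0<s<1$ the mapping $v_s(x)=v(sx)$ is $p$-harmonic and Lipschitz on $\overline\Om$. Thus $v_s=Hv_s$ and $|v_s|\le1$. Since $v_s\to v$ uniformly on $K$ as $s\to1$, the claim follows.
\end{proof}

\begin{remk}
Let us compare this with the scalar theory. For $m=1$, inequality~\eqref{eq:contraction} extends $H$ by continuity to all of $C(\bdy\Om)$, and the extension is the Perron solution. By Corollary~\ref{cor:dense}, for $m\ge2$ the functional $h\mapsto Hh(x_0)$ has no continuous extension to $C(\bdy\Om;\R^m)$, for any $x_0\in\Om$. So \eqref{eq:contraction} cannot be restored by inserting a constant, or even a modulus of continuity.

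The obstruction differs from those studied in~\cite{AS,ES}. In a $C^1$ domain every prime end is a rectifiably accessible singleton, and our solutions attain their boundary values at every point.
\end{remk}

\section{Examples}\label{sec:ex}

The first example shows how different the solutions of one problem can be. The other two mark the limits of the phenomenon.

\begin{example}
Let $\Om$ be the unit disc in $\C$, let $m=2$, and fix $r<r'<1$. The mappings $z$, $\bar z$ and $0$ are $p$-harmonic. By Corollary~\ref{cor:ball}, they are approximated within $\eps$ on $B(0,r')$ by solutions $u_1$, $u_2$ and $u_3$ of a single Dirichlet problem.

These solutions are bounded independently of $\eps$. By Theorem~\ref{thm:reg} and interpolation, the approximation therefore also holds in $C^1(B(0,r))$ as $\eps\to0$. So, for small $\eps$, three $p$-harmonic mappings with the same continuous boundary values behave as follows on $B(0,r)$. The first is an orientation preserving diffeomorphism onto its image, the second is an orientation reversing one, and the third is almost constant.
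\end{example}

\begin{example}\label{ex:holder}
Let $f\in C^{0,\alpha}(\bdy\Om;\R^m)$ with $1-1/p<\alpha\le1$. Its Whitney extension $h$ satisfies $|Dh|\le Cd^{\alpha-1}$ in $\Om$, so $h\in W^{1,p}(\Om;\R^m)$. By Lemma~\ref{lem:unique} and Proposition~\ref{prop:exist}, $\Sol(f)$ consists of exactly one mapping.

Lemma~\ref{lem:unique} also shows that if one element of $\Sol(f)$ has finite energy, then it is the only element. Hence, for the data in Corollary~\ref{cor:dense}, all solutions have infinite energy.
\end{example}

\begin{example}
None of the assumptions $m\ge2$, $p\ne2$ and $n\ge2$ can be dropped. For $m=1$ uniqueness follows from the comparison principle, for $p=2$ it follows from linearity and~\eqref{eq:max}, and for $n=1$ all solutions are affine. Thus \eqref{eq:DP} is uniquely solvable in the ball for all continuous data if and only if $m=1$, $p=2$ or $n=1$.

The coupling of the components is also essential. The energy $\sum_i\int_\Om|\nabla u^i|^p\,dx$ is comparable to the $p$-energy. Its Dirichlet problem splits into scalar ones, and is therefore well posed.
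\end{example}

\section{The size of the solution set}\label{sec:size}

We conclude by showing that the data of Corollary~\ref{cor:dense} have uncountably many solutions, and that such data are exceptional in the sense of Baire category.

\begin{thm}\label{thm:structure}
\textup{(a)} For every $f\in C(\bdy\Om;\R^m)$, the set $\Sol_0(f)$ is nonempty, compact and connected. Consequently, for a dense set of $f$, the solutions of~\eqref{eq:DP} contain a nondegenerate continuum.

\textup{(b)} The set of $f$ for which \eqref{eq:DP} has exactly one solution is a dense $G_\delta$ subset of $C(\bdy\Om;\R^m)$.
\end{thm}

\begin{proof}
(a) We work in $C(\Om;\R^m)$ with the metrizable topology of locally uniform convergence. On the compact set $\Sol(f)$ this topology agrees with the uniform one. Let $X_k$ be the closure of
\[
 \{Hh:h\text{ is Lipschitz and }\|h-f\|<1/k\}.
\]
It is compact by~\eqref{eq:max} and Theorem~\ref{thm:reg}. By Proposition~\ref{prop:exist}, $H$ is continuous on the Lipschitz data equipped with the supremum norm. Thus $X_k$ is the closure of a continuous image of a convex set, and so it is connected.

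The intersection of the decreasing sequence $\{X_k\}_k$ is therefore nonempty, compact and connected. By Proposition~\ref{prop:exist}(b) it equals $\Sol_0(f)$. The last claim in (a) now follows from Corollary~\ref{cor:dense}.

(b) By Proposition~\ref{prop:exist}(b), the set $\{f:\diam\Sol(f)\ge1/k\}$ is closed for each $k$. By Proposition~\ref{prop:exist}(a), it contains no Lipschitz mapping. The set in (b) is the intersection of the complements of these sets, and it contains all Lipschitz data.
\end{proof}

\begin{remk}\label{rem:open}
The wavelengths in Lemma~\ref{lem:step} are chosen by a compactness argument, so the proof gives no explicit modulus of continuity for $f$. We do not know whether uniqueness can fail for H\"older continuous data. By Example~\ref{ex:holder}, the exponent of such data would be at most $1-1/p$.
\end{remk}

\end{document}
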